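\documentclass{amsart}
\usepackage{amssymb, mathrsfs}

\title{Thurston transversality in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\XX}{\mathscr{X}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\begin{document}
\begin{abstract}
By Thurston's rigidity theorem, the critical orbit relations of a complex PCF rational function, other than a flexible Latt\`es map, cut it out of moduli space as a reduced point. In characteristic $p$ the solutions to these relations can be non-reduced, and can move in families. We show that both failures are exponentially rare, in every degree and every odd characteristic. We count asymptotically the components of the locus of maps whose critical points have given preperiods and large given periods, and prove that all but an exponentially small proportion are reduced points. These points lift uniquely to PCF maps over the Witt vectors. As a consequence, a positive proportion of complex PCF maps are unramified and have good reduction at any given odd prime, and for polynomials of degree less than $p$ the proportion is one.
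\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $f\in k(z)$ be a separable rational function of degree $d\geq 2$ over an algebraically closed field $k$. Its ramification divisor has degree $N=2d-2$, and a \emph{critical marking} is an ordering $c_1,\ldots,c_N$ of the points of this divisor. The map is \emph{post-critically finite} (PCF) if every $c_i$ has finite orbit, and we say that it has \emph{type} $(\mm,\nn)$ if $c_i$ has exact preperiod $m_i\geq 0$ and exact eventual period $n_i\geq 1$. The maps of a given type satisfy $N$ equations
\begin{equation}\label{eq:relations}
f^{m_i+n_i}(c_i)=f^{m_i}(c_i),\qquad 1\leq i\leq N,
\end{equation}
on a moduli space of dimension $N$.

Over $\CC$, and away from the flexible Latt\`es maps, Thurston rigidity~\cite{DH} gives two conclusions. The solutions to~\eqref{eq:relations} are isolated, and when the critical orbits are disjoint the equations are transverse. Neither conclusion survives in characteristic $p$. Ingram~\cite{Ingram} has shown that the largest families of PCF polynomials have dimension exactly $\lfloor d/p\rfloor$, and Faber's maps with a single critical point~\cite{Faber} give families of rational functions. Transversality fails even when $p>d$. The parameters at which $0$ has period three under $z^2+c$ are the roots of $c^3+2c^2+c+1$, and two of these collide modulo $23$. Pink~\cite{Pink} asks when such infinitesimal deformations occur, and Ingram suggests that a general PCF family of rational functions may be smaller than the extreme examples. We will show that in odd characteristic the general family is a single reduced point.

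Assume throughout that $m_1+n_1\geq 3$, so that a marked map of type $(\mm,\nn)$ has exactly one conjugate with $c_1=0$, $f(0)=1$, and $f(1)=\infty$. The separable marked maps normalized in this way form a locally closed subscheme
\[
\XX_d\subseteq \PP^{2d+1}\times(\PP^1)^N
\]
over $\ZZ$, and we write $\XX_d^\circ$ for the open subscheme on which the $c_i$ are distinct. Let $Z(\mm,\nn)\subseteq\XX_d$ be the locus of maps of type $(\mm,\nn)$, which is open in the subscheme defined by~\eqref{eq:relations}. A point of $Z(\mm,\nn)$ over $k$ is \emph{transverse} if it lies in $\XX_d^\circ$ and the equations~\eqref{eq:relations} have independent differentials there. We write $t_k(\mm,\nn)$ for the number of transverse points, and $\deg Z_k(\mm,\nn)$ for the sum of the degrees, in the Segre embedding, of all of the irreducible components over $k$. Each isolated point contributes $1$ to this sum, and each component of positive dimension contributes at least $1$. Finally, set
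\[
D(\mm,\nn)=\prod_{i=1}^N D(m_i,n_i),\qquad
D(m,n)=\begin{cases} d^n & m=0,\\ (d-2)d^n & m=1,\\ (d-1)d^{m+n-1} & m\geq 2.\end{cases}
\]

\begin{theorem}\label{thm:main}
For each $d\geq 2$ there are constants $C,\delta>0$ with the following property. For every characteristic $p\neq 2$, including $p=0$, there is a real number $\kappa_{d,p}>0$ such that, over any algebraically closed field $k$ of characteristic $p$,
\[
(1-Cd^{-\delta\nu})\kappa_{d,p}D(\mm,\nn)\leq t_k(\mm,\nn)\leq \deg Z_k(\mm,\nn)\leq (1+Cd^{-\delta\nu})\kappa_{d,p}D(\mm,\nn)
\]
for all types $(\mm,\nn)$, where $\nu=\min_i n_i$. In particular, among the irreducible components of all of the $Z_k(\mm,\nn)$ with $\sum_i(m_i+n_i)\leq T$, the transverse points make up a proportion $1-O(1/T)$.
\end{theorem}

There is no hypothesis relating $p$ to $d$, the upper bound includes the wildly ramified maps, and the error term does not depend on $p$. Characteristic $2$ must be excluded, since no map there has a simple critical point. Note that the theorem counts components, so a family is weighted by its degree and not by its infinitely many points. The exponent $\delta$ that we obtain is explicit, but small.

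Most earlier work in positive characteristic concerns finiteness. In addition to~\cite{Ingram}, see Levy~\cite{Levy}, Benedetto, Ingram, Jones, and Levy~\cite{BIJL}, and Pink~\cite{Pink}; the last two papers prove finiteness for quadratic rational functions when $p\neq 2$. Transversality modulo $p$ is known for certain polynomials with inseparable reduction, by Gleason's argument for $z^2+c$ modulo $2$ and its extensions by Silverman~\cite{SilvermanRigidity} and Epstein~\cite{Epstein}. Its failure at other primes was studied by Hutz and Towsley~\cite{HT}. We do not know of an earlier asymptotic for the number of transverse points in a fixed odd characteristic, even for $z^2+c$. Over $\CC$, where transversality is available from the outset, maps with periodic critical points were counted by Kiwi and Rees~\cite{KR} for $d=2$, and asymptotically by Gauthier, Okuyama, and Vigny~\cite{GOV} for all $d$. The constant in~\cite{GOV} is the mass of the bifurcation measure of Bassanelli and Berteloot~\cite{BB}, and $\kappa_{d,p}$ is an algebraic counterpart of that mass.

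Transversality lets us pass between the two characteristics.

\begin{theorem}\label{thm:lift}
Let $p$ be an odd prime. Every transverse point of $Z(\mm,\nn)$ over a finite field $\FF_q$ of characteristic $p$ lifts uniquely to a point of $Z(\mm,\nn)$ over the Witt vectors $W(\FF_q)$, and the lift is a PCF map defined over a number field. For any embedding $\overline{\QQ}\to\overline{\QQ}_p$, these lifts account for a proportion
\[
\kappa_{d,p}/\kappa_{d,0}+O(d^{-\delta\nu})
\]
of the complex maps of type $(\mm,\nn)$, as $\nu\to\infty$. The ratio $\kappa_{d,p}/\kappa_{d,0}$ is positive, and tends to $1$ as $p\to\infty$.
\end{theorem}

In the usual analogy between PCF maps and elliptic curves with complex multiplication, these play the part of the canonical lifts of ordinary curves. For $d=2$, Pink~\cite{Pink} proved that every PCF map in odd characteristic lifts, but his lifts can be ramified and need not be unique.

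For polynomials we can be more explicit. Here we mark the $N=d-1$ finite critical points, normalize so that $c_1=0$ and $f(0)=1$, and otherwise keep the definitions above.

\begin{theorem}\label{thm:poly}
Theorems~\ref{thm:main} and~\ref{thm:lift} hold for polynomials of degree $d$ in every characteristic not dividing $2d$. If $p>d$ or $p=0$, then the constant is $1/(d(d-1))$. Thus for $p>d$, reduction modulo a prime above $p$ is a bijection between the marked polynomials of type $(\mm,\nn)$ over $\overline{\QQ}$ and over $\overline{\FF}_p$, once a proportion $O(d^{-\delta\nu})$ is discarded from each side.
\end{theorem}

For example, if $f_c(z)=z^2+c$, then all but $O(2^{(1-\delta)n})$ of the $2^{n-1}$ roots of $f_c^n(0)$ remain simple modulo $p$, uniformly in $p$.

The upper bound in Theorem~\ref{thm:main} is a form of B\'ezout's theorem, and most of the work goes into the lower bound. We impose the relations one at a time, so that at each step we must show that an equation $f^n(x)=y$ on a curve has mostly simple solutions. Following an idea of Silverman~\cite{SilvermanIntegers}, we replace $y$ by its $d^b$ preimages $\beta$ under $f^b$. In characteristic zero one could now turn to Yamanoi's theorem~\cite{Yamanoi}, as in~\cite{GNT}, but that is not available here (see~\cite{Hindes} for Diophantine approximation to iterated preimages in characteristic $p$). Instead we choose a derivation $\partial$, and detect multiple solutions with a polynomial vanishing at the points $(\beta,\partial\beta)$. Auxiliary differential polynomials go back at least to Osgood~\cite{Osgood}, and the same lifting underlies the bound of Ellenberg, Solymosi, and Zahl~\cite{ESZ} on tangencies between plane curves. The dynamics enters in showing that few of the points $(\beta,\partial\beta)$ lie on any curve of low degree. Two further ingredients are needed. The curves that arise in the induction have exponentially large degree, and we must show that their genus and their number of singular points are not much larger. We must also show that $\kappa_{d,p}>0$ without the bifurcation measure, which we do by degenerating to $z^d$, or to a nearby family, through maps that are tame above $0$ and $\infty$.

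Every separable map over a finite field is PCF, and one could order these maps by their field of definition instead of by their type. Our method does not reach the following question.

\begin{question}
Let $p$ be odd. Does the proportion of transverse points in $\XX_d(\FF_{p^r})$ tend to $1$ as $r\to\infty$?
\end{question}

Section~\ref{sec:volume} defines $\kappa_{d,p}$ and proves the upper bound, and Section~\ref{sec:positive} shows that $\kappa_{d,p}$ is positive. Sections~\ref{sec:tangent} and~\ref{sec:simple} treat a single relation on a curve. The induction is carried out in Section~\ref{sec:transverse}, and the three theorems are deduced in Section~\ref{sec:proofs}.

\section{Degrees and volumes}\label{sec:volume}

From now on $k$ has characteristic $p\neq 2$, possibly zero. Implied constants depend only on $d$ unless we say otherwise. We let $X$ be either $\XX_d\otimes k$, with $N=2d-2$, or its polynomial analogue, with $N=d-1$ and $p\nmid d$, and we let $X^\circ$ be the locus on which the $c_i$ are distinct. For $f=A/B$, the ramification divisor is defined by the Wronskian $W_f=A'B-AB'$, viewed as a binary form of degree $2d-2$.

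A first-order deformation $f+\epsilon\dot f$ of $f$ is \emph{trivial} if $\dot f=\sigma\circ f-f'\sigma$ for some global vector field $\sigma$ on $\PP^1$, that is, if it arises from conjugation by $z+\epsilon\sigma(z)$. For a derivation $\partial$ of the field of coefficients, we write $f^\partial$ for the deformation $\dot f$ obtained by applying $\partial$ to the coefficients.

\begin{lemma}\label{lem:moduli}
The space $X$ has pure dimension $N$, and $X^\circ$ is smooth and dense in it. The latter is open in the zero locus of a list of multihomogeneous equations, independent of $k$, whose differentials are independent along $X^\circ$. If $K$ is the function field of a curve in $X^\circ$, and $\partial\neq 0$ is a $k$-derivation of $K$, then $f^\partial$ is non-trivial over $\overline{K}$.
\end{lemma}

\begin{proof}
The space of all separable marked maps is finite and flat over the separable locus in $\Rat_d$, being a base change of $(\PP^1)^N\to\PP^N$. Where the $c_i$ are distinct it is \'etale, and is defined by the equations $W_f(c_i)=0$. This part is dense as soon as it is non-empty. For distinct $t_i$, the critical points of $\mu z+\sum_{i=1}^{d-1}(z-t_i)^{-1}$ form the fibre above $\mu$ of $\sum(z-t_i)^{-2}$, which is separable as $p\neq 2$, so they are distinct for general $\mu$. The open set on which $c_1,f(c_1),f^2(c_1)$ are distinct is isomorphic to $\PGL_2\times X$, and the first two claims follow. For polynomials, use the affine group and the example $z^d+z^2-\mu z$.

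The derivation $\partial$ gives a nonzero tangent vector $(f+\epsilon f^\partial, c_i+\epsilon\partial c_i)$ to $X^\circ$. If $z+\epsilon\sigma$ conjugates $f$ to $f+\epsilon f^\partial$, then it respects the markings, because the critical points are simple. In the polynomial case it is also affine, since otherwise $\sigma\circ f-f'\sigma$ would have degree $2d$. Both marked maps are normalized, so $\sigma=0$ and the tangent vector vanishes, a contradiction.
\end{proof}

Let $V$ be an irreducible variety of dimension $r$, let $f$ be a map of degree $d$ over $k(V)$, and let $x\in\PP^1(k(V))$. On a projective model of $V$ on which $f$ and $x$ define morphisms to $\PP^{2d+1}$ and $\PP^1$, write $[f]$ and $[x]$ for the pull-backs of $\mathcal{O}(1)$. These classes are nef, and their intersection numbers are independent of the model. We write $E\leq E'$ if a multiple of $E'-E$ is effective, and note that such inequalities persist on intersecting with nef classes. The next lemma is Tate's telescoping argument, and the limit is an intersection number of the sort studied in~\cite{YZ}.

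\begin{lemma}\label{lem:volume}
For $a'\geq a\geq 0$ we have
\begin{equation}\label{eq:tate}
-3d^{-a}[f]\leq d^{-a'}[f^{a'}(x)]-d^{-a}[f^a(x)]\leq 3d^{-a}[f].
\end{equation}
Given $x_1,\ldots,x_r\in\PP^1(k(V))$, there is a number $\kappa(V;x_1,\ldots,x_r)\geq 0$ such that, with $H=[f]+\sum[x_i]$,
\[
\prod_{i=1}^r d^{-a_i}[f^{a_i}(x_i)]=\kappa(V;x_1,\ldots,x_r)+O_r\left(d^{-\min a_i}H^r\right).
\]
This number is invariant under conjugation by $\PGL_2(k(V))$, and a finite extension of $k(V)$ multiplies it by the degree of the extension.
\end{lemma}

\begin{proof}
The sections $A(x)$ and $B(x)$ of $d[x]+[f]$ define $f(x)$, and their common divisor is bounded by the divisor of the resultant, which has class $2d[f]$. Hence
\[
-(2d-1)[f]\leq [f(x)]-d[x]\leq [f],
\]
and summing a geometric series gives~\eqref{eq:tate}. In particular $d^{-a}[f^a(x_i)]\leq 3H$. Changing one $a_i$ at a time now gives the limit and the error term. The displayed inequality in degree one shows that a conjugation $\gamma$ changes each $[f^a(x_i)]$ by at most the fixed class $[\gamma]$, and the last claim is the projection formula.
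\end{proof}

We define $\kappa=\kappa(X)$ to be the sum of $\kappa(V;c_1,\ldots,c_N)$ over the irreducible components $V$ of $X$. It depends on $k$ only through $p$, and it is the constant $\kappa_{d,p}$ of the introduction. On $X$, the class $H=[f]+\sum[c_i]$ is the hyperplane class of the Segre embedding, and $H^N\ll 1$ by Lemma~\ref{lem:moduli} and B\'ezout's theorem. In particular $\kappa\ll 1$.

We will use the following version of the refined B\'ezout inequality (compare \cite[\S12.3]{Fulton}).

\begin{lemma}\label{lem:bezout}
Let $H,E_1,\ldots,E_N$ be nef line bundles on an irreducible projective variety of dimension $N$, and let $\sigma_i$ be a section of $E_i$, possibly zero. Summing over the irreducible components $W$ of the common zero set of the $\sigma_i$, we have
\[
\sum_W H^{\dim W}\cdot W\leq \prod_{i=1}^N(E_i+H).
\]
\end{lemma}

\begin{proof}
For a component $W$ of $\{\sigma_1=\cdots=\sigma_j=0\}$, set
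\[
w_j(W)=H^{\dim W-N+j}\cdot\prod_{i>j}(E_i+H)\cdot W.
\]
If $W$ is a component at stage $j-1$, then expanding the factor $E_j+H$ writes $w_{j-1}(W)$ as a sum of two non-negative terms. If $\sigma_j$ vanishes on $W$, then the second is $w_j(W)$. If not, then the first bounds the sum of $w_j$ over the components of the divisor of $\sigma_j|_W$. So the total weight does not increase with $j$.
\end{proof}

To work with an exact preperiod, we remove the extraneous factors from~\eqref{eq:relations}. Given a marked critical point $c$ and a pair $(m,n)$, define an integer $r$ and an effective divisor $\Theta$ on $\PP^1$, of degree $\theta$, by
\begin{equation}\label{eq:targets}
\begin{array}{llll}
m=0: & r=n, & \Theta=(c), & \theta=1;\\
m=1: & r=n, & \Theta=f^*(f(c))-2(c), & \theta=d-2;\\
m\geq 2: & r=m+n-1, & \Theta=f^*(f^m(c))-(f^{m-1}(c)), & \theta=d-1.
\end{array}
\end{equation}
Then $D(m,n)=\theta d^r$. If $c$ has preperiod $m$ and period $n$, then $f^r(c)\in\Theta$, and this in turn implies $f^{m+n}(c)=f^m(c)$. When $D(\mm,\nn)=0$ the locus $Z(\mm,\nn)$ is therefore empty, and we exclude this case from now on, so that
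\[d^{m_i+n_i-1}\leq D(m_i,n_i)\leq d^{m_i+n_i}.\]

\begin{lemma}\label{lem:upper}
We have $\deg Z_k(\mm,\nn)\leq(\kappa+O(d^{-\nu}))D(\mm,\nn)$.
\end{lemma}

\begin{proof}
Work on the closure of the graph of the finitely many morphisms $f^a(c_i)\colon X\to\PP^1$ that occur, one component at a time. Let $y_i=f^{\max(m_i-1,0)}(c_i)$. The form $A(z)B(y)-A(y)B(z)$ is divisible by $z-y$, and by its square on the locus $W_f(y)=0$. So the condition $f^{r_i}(c_i)\in\Theta_i$ is the vanishing of a section of
\[
E_i=\theta_i[f^{r_i}(c_i)]+\theta_i[y_i]+2[f],
\]
with the last term omitted if $m_i=0$. The set $Z_k(\mm,\nn)$ is open in the common zero set of these sections. Since $[y_i]\leq 3d^{m_i}H$, we have
\[
E_i+H\leq D(m_i,n_i)\left(d^{-r_i}[f^{r_i}(c_i)]+O(d^{-\nu})H\right).
\]
As $r_i\geq\nu$, the claim follows from Lemmas~\ref{lem:bezout} and~\ref{lem:volume}.
\end{proof}

\section{Positivity of the volume}\label{sec:positive}

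We will show that $\kappa>0$ by restricting to a chain of subvarieties, at each step of which one more critical point falls onto a superattracting fixed point. By convention, $\kappa(V)=1$ when $V$ is a point.

\begin{lemma}\label{lem:restrict}
Let $V$ be irreducible of dimension $r\geq 1$, with morphisms $f\colon V\to\Rat_d$ and $x_1,\ldots,x_r\colon V\to\PP^1$, and let $V'\subseteq V$ be irreducible and closed of codimension one. Let $\alpha\in\PP^1(k)$ be fixed by every map in the family. Suppose that $x_1=\alpha$ and $f'(\alpha)=0$ on $V'$, but that no $f^a(x_1)$ is identically $\alpha$ on $V$. If $\kappa(V';x_2,\ldots,x_r)>0$, then $\kappa(V;x_1,\ldots,x_r)>0$.
\end{lemma}

\begin{proof}
Take $\alpha=0$. If $x\neq 0$ is in the maximal ideal of the local ring of $V$ at $V'$, then so is $f(x)/x$. Hence $\ord_{V'}f^a(x_1)\geq a$. For $a'\geq a$, set $\Lambda=\prod_{i\geq 2}d^{-a'}[f^{a'}(x_i)]$, on a model containing $V$ as an open subset. By~\eqref{eq:tate} and nefness,
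\[
a\,\Lambda\cdot\overline{V'}\leq \Lambda\cdot[f^a(x_1)]\leq \Lambda\cdot\left(d^{a-a'}[f^{a'}(x_1)]+3[f]\right).
\]
Letting $a'\to\infty$ gives
\[
a\,\kappa(V';x_2,\ldots,x_r)\leq d^a\kappa(V;x_1,\ldots,x_r)+3^rH^r.
\]
This holds for all $a$, so the coefficient of $d^a$ is not zero.
\end{proof}

\begin{lemma}\label{lem:positive}
We have $\kappa(X)>0$.
\end{lemma}

\begin{proof}
Let $U_0\subseteq\AA^{2d-2}$ be the space of separable maps of degree $d$ of the form
\[
f(z)=z\prod_{i=1}^{d-1}\frac{z-s_i}{1-t_iz}.
\]
These fix $0$ and $\infty$, and each conjugacy class occurs only finitely many times.

Set $d'=d$ if $p\nmid d$, and $d'=d-1$ otherwise. We merge the zeros two at a time until $0$ is a zero of order $d'$, as follows. Suppose that $0$ has order $e<d'$ and the other zeros are simple. If $p\nmid e+1$, merge a simple zero with $0$. Otherwise $e+2\leq d'$, and we merge two simple zeros with each other, and then merge the resulting double zero with $0$. Since $p\neq 2$, no zero ever has order divisible by $p$, and the first move makes $0$ critical. Apply this procedure first to the poles and $\infty$, and then to the zeros. We obtain linear sections $U_0\supset U_1\supset\cdots\supset U_{2d'-2}$, where $U_j$ has codimension $j$, and the generic map in $U_j$ has exactly $j$ critical points above $\{0,\infty\}$, counted with multiplicity.

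In the finite cover of $U_0$ on which the critical points are marked, choose a chain of irreducible subvarieties $V_j$ lying over the $U_j$. Number the critical points so that $c_1,\ldots,c_j$ are the ones above $\{0,\infty\}$ on $V_j$.

We claim that $f^a(c_i)$ is not identically $0$ or $\infty$ on $V_j$, for $i>j$ and $a\geq 1$. The connected group $\mathbb{G}_m$ acts by $f(z)\mapsto\lambda^{-d}f(\lambda z)$ and $c_i\mapsto c_i/\lambda$, preserving $U_j$ and hence $V_j$. So along with a general $f$, the family $V_j$ contains a conjugate of $\mu f$ by a scaling, for every $\mu\neq 0$. Since $f(c_i)\neq 0,\infty$ and $f(\infty)=\infty$, the rational functions $(\mu f)^a(c_i)$ have poles at $\mu=\infty$ of orders strictly increasing with $a$. This proves the claim, and shows that $c_i$ has infinite orbit at the generic point of $V_j$.

Write $\kappa_j=\kappa(V_j;c_{j+1},\ldots,c_{2d-2})$. Replacing a marked point by its image multiplies this number by $d$. So Lemma~\ref{lem:restrict}, with $x_1=f(c_{j+1})$, shows that $\kappa_{j+1}>0$ implies $\kappa_j>0$. If $p\nmid d$, then the chain ends at the point $z^d$, and every $\kappa_j$ is positive.

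If $p\mid d$, then $d\geq 3$ and the chain ends at the surface $f(z)=z^{d-1}(z-s)/(1-tz)$. The two remaining critical points are the roots of $tz^2-2stz+s$, and each satisfies $f(c)=-(s/t)c^{d-2}$. Consider the curve
\[
t=-u^{d-2},\qquad s=\frac{u^d}{2u^{d-1}+1},
\]
on which they are $c=u$ and $c'=-u/(2u^{d-1}+1)$. Here $f(c)=s$, and so $f^2(c)=0$. At a root of $2u^{d-1}+1$, the function $t$ is a unit, $s$ has a simple pole, and $f(c')$ has a pole of order $d-1\geq 2$. It follows that $f^a(c')$ has a pole of order $(d-1)^a$. Its degree is unbounded, so by~\eqref{eq:tate} the volume of $c'$ on this curve is positive. Apply Lemma~\ref{lem:restrict} to a curve in $V_{2d-4}$ lying over this one, with $x_1=f^2(c)$. We get $\kappa_{2d-4}>0$, and again every $\kappa_j$ is positive.

Normalizing gives a generically finite rational map from $V_0$ to $X$, or from $V_{d-1}$ to $X$ in the polynomial case. The result now follows from the last part of Lemma~\ref{lem:volume}.
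\end{proof}

\section{Curves in the tangent bundle}\label{sec:tangent}

In this section $\Omega$ is any algebraically closed field, $f\in\Omega(z)$ is separable of degree $d$ with at least five post-critical points, and $\dot f$ is a non-trivial first-order deformation of $f$. Let $\mathcal{T}$ be the tangent bundle of $\PP^1$, whose total space is the set of points of $\PP^1$ over $\Omega[\epsilon]/(\epsilon^2)$. Then $f+\epsilon\dot f$ defines a morphism
\[
F\colon \mathcal{T}\to\mathcal{T},\qquad F(z,s)=\left(f(z),\,f'(z)s+\dot f(z)\right).
\]
We will show that the fibres of $F^b$ do not concentrate on curves of low degree. Define $0<\eps<1/16$ by
\[
d^{6(1-16\eps)}=d^6-1.
\]

Let $\Gamma\subseteq\mathcal{T}$ be an irreducible curve other than a fibre of $\mathcal{T}\to\PP^1$, and let $\Gamma_j$ be the closure of $F^j(\Gamma)$. Since $f'\neq 0$, the function field of $\Gamma_j$ is generated over that of $\Gamma_{j+1}$ by $z$, and so $\Gamma_j\to\Gamma_{j+1}$ has degree at most $d$. On the smooth projective model of $\Gamma$ we view $s$ as a rational section of $z^*\mathcal{T}$, and we call $\Gamma$ \emph{complete} if this section has no poles. Images of complete curves are complete.

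\begin{lemma}\label{lem:complete}
If $\Gamma$ is complete, then $\Gamma\to\Gamma_6$ has degree at most $d^6-1$.
\end{lemma}

\begin{proof}
The sets of critical values of the $f^j$ increase strictly until they stabilize, so $g=f^5$ has at least five critical values. It follows that for $m\geq 1$ and global sections $\tau,\tau_0$ of $\mathcal{T}^{\otimes m}$,
\begin{equation}\label{eq:five}
\tau\circ g=(g')^m\tau_0\quad\text{implies}\quad\tau=0.
\end{equation}
Indeed, at a point of ramification index $e\geq 2$ the right side vanishes to order at least $m(e-1)$. So $\tau$ vanishes to order at least $m/2$ at each critical value, while $\mathcal{T}^{\otimes m}$ has degree $2m$.

Suppose that $\Gamma\to\Gamma_6$ has degree $d^6$. Then each step has degree $d$, and $\Gamma_0,\ldots,\Gamma_6$ all have the same degree $e$ over $\PP^1$. Let $P_j(z,s)$ be the monic minimal polynomial of $s$ over $\Omega(z)$ on $\Gamma_j$. By completeness, its coefficient of $s^{e-i}$ is a global section of $\mathcal{T}^{\otimes i}$. Writing $F^5=(g,g's+\dot g)$ and comparing degrees, we have
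\[
P_5(g(z),g'(z)s+\dot g(z))=g'(z)^eP_0(z,s).
\]
In particular $P_0$ and $P_5$ have the same number $e'$ of distinct roots, each of multiplicity $q=e/e'$, and they are separable polynomials in $s^q$. If $e'\geq 2$, then their discriminants as polynomials in $s^q$ contradict~\eqref{eq:five}, with $m=qe'(e'-1)$.

If $e'=1$ and $e>1$, then $e$ is a power of the characteristic and $P_j=s^e-a_j(z)$ for $j=0,5$, with $a_5\circ g=(g')^ea_0+\dot g^e$. The transition functions of $\mathcal{T}^{\otimes e}$ have zero derivative, so $a_j'$ is a global section of $\mathcal{T}^{\otimes(e-1)}$, and it is nonzero because $P_j$ is irreducible. Differentiating gives $a_5'\circ g=(g')^{e-1}a_0'$, again contradicting~\eqref{eq:five}.

So $e=1$, and each $\Gamma_j$ is the graph of a global vector field $\sigma_j$, with
\[\sigma_{j+1}\circ f=f'\sigma_j+\dot f\qquad (0\leq j\leq 5).\]
The differences $\tau_j=\sigma_{j+1}-\sigma_j$ satisfy $\tau_{j+1}\circ f=f'\tau_j$, whence $\tau_5\circ g=g'\tau_0$. By~\eqref{eq:five} we have $\sigma_6=\sigma_5$, and so $\dot f$ is trivial, contrary to hypothesis.
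\end{proof}

\begin{lemma}\label{lem:zero}
Let $b$ be a positive multiple of $4$, and let $\zeta\in\mathcal{T}$ lie above a point that is not a critical value of $f^b$. A nonzero polynomial $P(z,s)$ of degree at most $e\geq 1$ in each variable vanishes on at most $O(e^3d^{(1-4\eps)b})$ of the $d^b$ points of $S=F^{-b}(\zeta)$.
\end{lemma}

\begin{proof}
The polynomial has at most $2e$ irreducible factors, and a fibre of $\mathcal{T}$ contains at most one point of $S$. So let $\Gamma$ be the curve defined by a factor that involves $s$, and let $\delta_j$ be the degree of $\Gamma\to\Gamma_j$.

The section $s$ of $z^*\mathcal{T}$ has at most $e$ poles on $\Gamma$, with multiplicity. In local trivializations $F$ is affine in $s$ with regular coefficients, so the polar divisor on $\Gamma_j$ pulls back to a divisor bounded by the polar divisor on $\Gamma$. Hence $\Gamma_j$ is complete as soon as $\delta_j>e$. The first such $\delta_j$ is at most $de$, and by Lemma~\ref{lem:complete} every six further steps multiply the degree by at most $d^6-1$. Thus for all $j$ we have
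\[
\delta_j\ll e\,d^{(1-16\eps)j}.
\]

Take $j=b/4$. The coordinates of $F^j$ have degree $O(ed^j)$ on $\Gamma$, so $\Gamma_j$ has $O(e^2d^{2j})$ singular points in the $(z,s)$-plane. The set $F^j(S)$ has $d^{b-j}$ points, of which at most one lies above $z=\infty$. Each has $d^j$ preimages in $S$, and a smooth point of $\Gamma_j$ has at most $\delta_j$ preimages on $\Gamma$. Therefore
\[
\#(\Gamma\cap S)\ll \delta_jd^{b-j}+e^2d^{3j}\ll e^2d^{(1-4\eps)b}.\qedhere
\]
\end{proof}

\section{Simple zeros}\label{sec:simple}

Let $L$ be the function field of a smooth projective curve of genus $g_L$ over $k$. For $x\in\PP^1(L)$, let $h_L(x)$ be the degree of the corresponding morphism to $\PP^1$. For $x\neq y$, let $(x\cdot y)_w$ be the intersection multiplicity of the two graphs above the place $w$, so that
\begin{equation}\label{eq:meet}
\sum_w(x\cdot y)_w=h_L(x)+h_L(y).
\end{equation}
We say that $x$ \emph{meets} $y$ at $w$ if $(x\cdot y)_w>0$.

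\begin{lemma}\label{lem:simple}
Let $f\in L(z)$ be separable of degree $d$, with at least five post-critical points, and suppose that $f^\partial$ is non-trivial for one, and hence every, nonzero $k$-derivation $\partial$ of $L$. Let $b$ be a positive multiple of $4$, and suppose that $y\in\PP^1(L)$ has $d^b$ distinct preimages $\beta\in\PP^1(L)$ under $f^b$, all with $h_L(\beta)\leq M$. Then for any $x\in\PP^1(L)$ with $f^b(x)\neq y$, the number of pairs $(\beta,w)$ with $(x\cdot\beta)_w=1$ is at least
\[
\left(1-O(d^{-\eps b})\right)d^bh_L(x)-O\left(d^{2b}(M+g_L)\right).
\]
\end{lemma}

\begin{proof}
After a change of coordinate over $k$, none of $x$, $y$, or the $\beta$ is $\infty$. By Riemann--Roch we may choose $\partial$, as a rational vector field on the curve, to have polar divisor $G$ of degree at most $3g_L$. For $u\in L$ with polar divisor $(u)_\infty$, we then have
\begin{equation}\label{eq:derivative}
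\ord_w\partial u\geq\ord_wu-1-G_w\quad\text{and}\quad(\partial u)_\infty\leq 2(u)_\infty+G.
\end{equation}
Define $F$ as in Section~\ref{sec:tangent}, with $\Omega=\overline{L}$ and $\dot f=f^\partial$. By the chain rule, the points $(\beta,\partial\beta)$ make up $F^{-b}(y,\partial y)$.

Set $e=\lceil d^{\eps b}\rceil$ and $R=(e+1)^2$, and for $u\in L$ let
\[
v(u)=\left(u^i(\partial u)^j\right)_{0\leq i,j\leq e}\in L^R\setminus\{0\}.
\]
If the $v(\beta)$ span $L^R$, choose $R-1$ of them that form a basis together with $v(x)$, and set these $\beta$ aside as a \emph{block}. Repeat this for as long as the remaining $v(\beta)$ span. When we stop, the remaining points $(\beta,\partial\beta)$ are zeros of a nonzero polynomial of degree at most $e$ in each variable. By Lemma~\ref{lem:zero}, all but $O(d^{(1-\eps)b})$ of the $\beta$ have been placed in blocks.

Let $x_1,\ldots,x_{R-1}$ be a block, put $x_0=x$, and let $Q\neq 0$ be the determinant with rows $v(x_0),\ldots,v(x_{R-1})$. By~\eqref{eq:derivative}, the entries of $v(x_i)$ have poles bounded by $B_i=e(3(x_i)_\infty+G)$, and so the divisor $\operatorname{div}(Q)+\sum B_i$ is effective.

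Write $\mu_w(u)=\max\{\ord_wu,0\}$, and suppose that $\mu=\mu_w(x-x_i)\geq 1$ for some $i\geq 1$. Then $x$ and $x_i$ have the same order of pole at $w$. Each entry of $v(x)-v(x_i)$ is a sum of products in which one factor is $x-x_i$ or $\partial(x-x_i)$, and so by~\eqref{eq:derivative} it has order at least $\mu-1-(B_0)_w$. Subtracting one row from the other, we see that $\operatorname{div}(Q)+\sum B_i$ has multiplicity at least $\mu-1$ at $w$. Taking degrees,
\[
\sum_w\max_{i\geq 1}\left(\mu_w(x-x_i)-1\right)^+\leq 3e\,h_L(x)+3eR(M+g_L).
\]
If $\mu_w(x-x_i)$ is maximal, then $\mu_w(x-x_j)\leq\mu_w(x_i-x_j)$ for the other $j\geq 1$. Since $\sum_w\mu_w(x_i-x_j)\leq 2M$, we may replace the maximum over $i$ by a sum, at the cost of adding $R^2M$ to the right side.

The function $x-x_i$ has at least $h_L(x)-M$ zeros with multiplicity, and its multiple zeros account for at most $2\sum_w(\mu_w(x-x_i)-1)^+$ of these. At a simple zero which is not one of the at most $M$ poles of $x_i$, we have $(x\cdot x_i)_w=1$. So this block contributes at least
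\[
(R-1-6e)h_L(x)-O\left(R^2(M+g_L)\right)
\]
pairs. Now sum over the blocks, noting that there are at most $d^b/(R-1)$ of them, that $e/(R-1)\leq d^{-\eps b}$, and that $R\ll d^b$.
\end{proof}

\section{Transverse maps}\label{sec:transverse}

The goal of this section is the lower bound matching Lemma~\ref{lem:upper}.

\begin{lemma}\label{lem:lower}
We have $t_k(\mm,\nn)\geq\left(\kappa-O(d^{-\eps\nu/20})\right)D(\mm,\nn)$.
\end{lemma}

To use Lemma~\ref{lem:simple}, we need to bound the genus of one component of an intersection that may have other, excess, components.

\begin{lemma}\label{lem:adjunction}
Let $Y$ be a product of projective spaces, of dimension $q+1\geq 2$, and let $E_1,\ldots,E_q$ be effective divisors that contain an irreducible curve $\Gamma$ and are transverse at its general point. Set $I=\sum E_i\cdot\Gamma$. Then the normalization of $\Gamma$ has genus $g$ with $2g-2\leq I$, and at most $I$ of its points lie above points where the $E_i$ are not transverse.
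\end{lemma}

\begin{proof}
We first show that $2g-2\leq(K_Y+\sum E_i)\cdot\Gamma$, for any smooth projective $Y$. If $\Gamma$ is smooth, then $\bigoplus\mathcal{O}(-E_i)|_\Gamma$ maps to the conormal bundle of $\Gamma$ by a generic isomorphism, and we compare degrees. Otherwise blow up a singular point of $\Gamma$, with exceptional divisor $E$, and replace each $E_i$ by its pull-back minus $E$. The hypotheses hold for the strict transform of $\Gamma$, and $K_Y+\sum E_i$ is replaced by its pull-back. Finitely many such steps make $\Gamma$ smooth. For our $Y$ we have $K_Y\cdot\Gamma\leq 0$, which gives the first claim.

Let $\sigma_i$ be a section defining $E_i$. The tangent bundle of $Y$ is globally generated, so there are global vector fields $v_1,\ldots,v_q$ for which $\det(d\sigma_i(v_j))$ is a nonzero section of $\mathcal{O}(\sum E_i)|_\Gamma$. It vanishes wherever transversality fails.
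\end{proof}

Since $\kappa\ll 1$, in proving Lemma~\ref{lem:lower} we may assume that $\nu\geq 80$. Set
\[
b=4\lfloor\nu/80\rfloor,\qquad \ell_i=m_i+n_i,\qquad D_i=D(m_i,n_i).
\]
It will not matter which critical point was used to normalize, so we renumber to have $\ell_1\leq\cdots\leq\ell_N$.

Choose a linear form $\xi$ in the Segre coordinates and a $\gamma\in\PGL_2(k)$ such that the open set $U\subseteq X^\circ$ on which $\xi\neq 0$, and on which every $\phi_i=\gamma(f^{2b}(c_i))$ is finite, is dense. Let $u_1,\ldots,u_N$ be general linear forms divided by $\xi$. We consider two kinds of conditions on $U$:
\[
(P_i)\quad c_i\text{ has preperiod $m_i$ and period $n_i$},\qquad\qquad (G_i)\quad \phi_i=u_i.
\]
The equation attached to $(P_i)$ is the one in~\eqref{eq:relations}. For $0\leq j\leq N$, let $t_j$ be the number of points of $U$ at which $(P_1),\ldots,(P_j),(G_{j+1}),\ldots,(G_N)$ hold and their equations are transverse. Thus $t_N\leq t_k(\mm,\nn)$.

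The functions $\xi'/\xi$, with $\xi'$ linear, span together with $\phi_i$ a linear system that embeds $U$, and $(G_i)$ is a general member. On a model where this system has no base points, its class $E_i$ satisfies $E_i\geq[f^{2b}(c_i)]$, because it contains the pencil spanned by $1$ and $\phi_i$. By Bertini's theorem for embeddings, the $N$ general members meet transversally, and only in $U$. So Lemma~\ref{lem:volume} gives
\begin{equation}\label{eq:start}
t_0=E_1\cdots E_N\geq\left(\kappa-O(d^{-2b})\right)d^{2bN}.
\end{equation}

Now fix $1\leq j\leq N$, and consider the $N-1$ conditions
\begin{equation}\label{eq:curve}
(P_1),\ldots,(P_{j-1}),(G_{j+1}),\ldots,(G_N).
\end{equation}
Let $\mathcal{C}_j$ be the set of closures of those irreducible components of this locus along which the equations are generically transverse. These are curves. The equation for $(P_i)$ has class at most $6d^{\ell_i}H$, and that for $(G_i)$ has class at most $4d^{2b}H$. Lemma~\ref{lem:bezout}, with the zero section of the trivial bundle as the last equation, gives
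\begin{equation}\label{eq:totaldegree}
\sum_{\Gamma\in\mathcal{C}_j}\deg\Gamma\ll D_1\cdots D_{j-1}d^{2b(N-j)}.
\end{equation}

Let $\Gamma\in\mathcal{C}_j$ have degree $\Delta$ and function field $K$. Let $h=h_L/[L:K]$ be the height on $\PP^1(\overline{K})$, and let $\hat h(x)=\hat h_\Gamma(x)=\lim d^{-a}h(f^a(x))$ be the canonical height. By~\eqref{eq:tate} we have $|\hat h-h|\leq 3\Delta$. Since $c_i$ and $u_i$ have height at most $\Delta$, we obtain
\begin{equation}\label{eq:heights}
\hat h(c_i)=0\ \text{ for }i<j,\qquad \hat h(c_j)\leq 4\Delta,\qquad \hat h(c_i)\leq 4d^{-2b}\Delta\ \text{ for }i>j.
\end{equation}
Call a place of $K$ \emph{regular} if it is centred at a point of $U$ at which the conditions~\eqref{eq:curve} hold and their equations are transverse.

\begin{lemma}\label{lem:genus}
The genus of $K$ is $O(\ell_j\Delta)$, and all but $O((\ell_j^2+d^{2b})\Delta)$ of its places are regular.
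\end{lemma}

\begin{proof}
The equations in~\eqref{eq:curve} have exponentially large degree, and we trade them for many equations of bounded degree. Enlarge $\PP^{2d+1}\times(\PP^1)^N$ by one factor $\PP^1$, with coordinate $z_{i,a}$, for each $i<j$ and $1\leq a\leq\ell_i$, and for each $i>j$ and $1\leq a\leq 2b$. Put $z_{i,0}=c_i$, and lift $\Gamma$ by setting $z_{i,a}=f^a(c_i)$. The lift satisfies the equations of Lemma~\ref{lem:moduli}, along with
\[
z_{i,a+1}=f(z_{i,a}),\qquad z_{i,\ell_i}=z_{i,m_i}\quad(i<j),\qquad \gamma(z_{i,2b})=u_i\quad(i>j).
\]
Above $U$ the first of these define a graph, so the whole system is transverse exactly where the equations in~\eqref{eq:curve} are. There are $O(\ell_j)$ equations, each of bounded degree and each involving at most two of the new coordinates. By~\eqref{eq:heights}, every new coordinate has canonical height at most $4\Delta$, and hence degree at most $7\Delta$. So Lemma~\ref{lem:adjunction} applies with $I\ll\ell_j\Delta$, bounding both the genus and the number of places at which transversality fails.

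At a place centred outside of $U$, either $\xi$, the resultant, or the form $W_f$ vanishes, or two of the $c_i$ meet, or some $\phi_i$ has a pole. There are $O(d^{2b}\Delta)$ such places. Finally, for $i<j$ the condition $(P_i)$ can fail only where two of the distinct points $c_i,\ldots,f^{\ell_i-1}(c_i)$ meet, and by~\eqref{eq:meet} this happens at $O(\ell_j^2\Delta)$ places.
\end{proof}

\begin{lemma}\label{lem:step}
The curve $\Gamma$ contains at least $D_j\left(\hat h(c_j)-O(d^{-\eps b}\Delta)\right)$ of the points counted by $t_j$.
\end{lemma}

\begin{proof}
Drop the subscript $j$ from $c_j,m_j,n_j,\ell_j,D_j$, and define $r,\Theta,\theta$ by~\eqref{eq:targets}. We may assume that $\hat h(c)>4d^{-b}\Delta$, as otherwise there is nothing to prove. Then $c$ has infinite orbit, and by~\eqref{eq:heights} every other critical point $c'$ of $f$ satisfies
\begin{equation}\label{eq:smaller}
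\hat h(f^a(c'))<\hat h(c)\qquad\text{for }0\leq a\leq b.
\end{equation}
This includes $c'=\infty$ in the polynomial case.

We first check that $\Theta$ consists of $\theta$ distinct points, none a critical value of $f^b$. For $m=0$ this is immediate from~\eqref{eq:smaller}. For $m\geq 1$, every point of the fibre $f^{-1}(f^m(c))$ has canonical height $d^{m-1}\hat h(c)$. So the only point of this fibre that can be reached from a critical point in at most $b$ steps (including zero steps) is $f^{m-1}(c)$. This point has multiplicity two in the fibre if $m=1$, and one otherwise, so it does not occur in $\Theta$. This proves the claim, and shows that the points of $\Theta$ are not critical when $m\geq 1$.

Let $\mathcal{B}$ be the set of the $\theta d^b$ preimages of $\Theta$ under $f^b$. Set $b'=b$ if $m=0$, and $b'=b+1$ otherwise. Every $\beta\in\mathcal{B}$ is then a simple solution to
\[
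f^{b'}(\beta)=f^m(c),
\]
so $L=K(\mathcal{B})$ is separable over $K$. Also $h(f^a(\beta))\ll d^m\Delta$ for $0\leq a\leq b'$.

Castelnuovo's inequality \cite[Theorem~3.11.3]{Stichtenoth} states that a function field generated by subfields of indices $e_1,e_2$ and genera $g_1,g_2$ has genus at most $e_1g_1+e_2g_2+(e_1-1)(e_2-1)$. Taking the second subfield to be $k(\beta)$, we see that adjoining one $\beta$ to an intermediate field $K'$ increases $g_{K'}/[K':K]$ by at most $d^{b+1}h(\beta)$. With Lemma~\ref{lem:genus}, this gives
\[
g_L/[L:K]\ll(\ell+d^{m+2b})\Delta.
\]

Derivations of $K$ extend to $L$, so Lemma~\ref{lem:moduli} shows that $f$ satisfies the hypotheses of Lemma~\ref{lem:simple}. Apply that lemma to each $y\in\Theta$, with $x=f^{r-b}(c)$. Note that $f^b(x)\neq y$ because $c$ has infinite orbit, and that $|h(x)-d^{r-b}\hat h(c)|\leq 3\Delta$. The number of pairs $(\beta,w)$ with $\beta\in\mathcal{B}$ and $(x\cdot\beta)_w=1$ is therefore at least
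\begin{equation}\label{eq:pairs}
[L:K]\left(D\hat h(c)-O\left((Dd^{-\eps b}+\ell d^{2b}+d^{m+4b})\Delta\right)\right).
\end{equation}

Discard the places $w$ of $L$ for which one of the following holds:
\begin{enumerate}
\item the place of $K$ below $w$ is not regular;
\item some $f^a(\beta)$, with $\beta\in\mathcal{B}$ and $0\leq a<b'$, meets a critical point at $w$;
\item $f^{m+n'}(c)$ meets $f^m(c)$ at $w$, for some proper divisor $n'$ of $n$;
\item $m\geq 1$ and some $y\in\Theta$ meets $f^{m-1}(c)$ at $w$.
\end{enumerate}
In the last three cases the two points are distinct in $\PP^1(L)$. By Lemma~\ref{lem:genus} and~\eqref{eq:meet}, we have discarded
\[O\left([L:K](\ell^2+d^{m+2b}+d^{m+n/2})\Delta\right)\]
places, each occurring in at most $d^{b+1}$ pairs. Since $b\leq n/20$ and $D\geq d^{\ell-1}$, each of $\ell^2d^{2b}$, $d^{m+4b}$, and $d^{m+n/2+b}$ is $O(Dd^{-b})$. So by~\eqref{eq:pairs} there remain at least
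\[[L:K]\,D\left(\hat h(c)-O(d^{-\eps b}\Delta)\right)\]
pairs.

Let $(\beta,w)$ be one of these, and let $v$ be the place of $K$ below $w$. By (1) and (2), the map $f^{b'}$ has good reduction at $w$ and is \'etale at the reduction of $\beta$. So no other point of $\mathcal{B}$ has the same reduction, and $\beta$ is determined by $w$. For the same reason,
\[
\left(f^{m+n}(c)\cdot f^m(c)\right)_w=\left(f^{b'}(x)\cdot f^{b'}(\beta)\right)_w=(x\cdot\beta)_w=1,
\]
and hence the multiplicity at $v$ is also $1$. By (3) and (4), the point $c$ has period exactly $n$ and preperiod exactly $m$ at the centre of $v$. Near that centre, the conditions~\eqref{eq:curve} define the smooth curve $\Gamma$, and the equation for $(P_j)$ has a simple zero on it. So the centre is counted by $t_j$. It determines $v$, and at most $[L:K]$ of our pairs lie above $v$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
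A point counted by $t_{j-1}$ or by $t_j$ lies on exactly one $\Gamma\in\mathcal{C}_j$. In the first case it is a simple zero on $\Gamma$ of $\phi_j-u_j$, and so
\[
t_{j-1}\leq\sum_{\Gamma\in\mathcal{C}_j}\left(d^{2b}\hat h_\Gamma(c_j)+4\deg\Gamma\right).
\]
Combining this with Lemma~\ref{lem:step} and~\eqref{eq:totaldegree} gives
\[
\frac{t_j}{D_1\cdots D_j\,d^{2b(N-j)}}\geq\frac{t_{j-1}}{D_1\cdots D_{j-1}\,d^{2b(N-j+1)}}-O(d^{-\eps b}).
\]
Starting from~\eqref{eq:start}, we obtain $t_N\geq(\kappa-O(d^{-\eps b}))D(\mm,\nn)$, and $b\geq\nu/20-4$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

It remains to see how the volume depends on the characteristic. The intersection number $\prod_i[f^a(c_i)]$ is the degree of
\[
\Phi_a=(f^a(c_1),\ldots,f^a(c_N))\colon X^\circ\to(\PP^1)^N.
\]
Over $\ZZ$, this morphism is finite and flat above a dense open subset of the target, and that subset meets all but finitely many fibres. So its degree is the same in characteristic $p$ as in characteristic zero, for all but finitely many $p$. The error term in Lemma~\ref{lem:volume} is uniform in $p$, so $\limsup_{p\to\infty}|\kappa_{d,p}-\kappa_{d,0}|\ll d^{-a}$ for every $a$. With Lemma~\ref{lem:positive}, this gives
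\begin{equation}\label{eq:limit}
\lim_{p\to\infty}\kappa_{d,p}=\kappa_{d,0}\qquad\text{and}\qquad\inf_{p\neq 2}\kappa_{d,p}>0.
\end{equation}
The same holds for polynomials, with $p\nmid 2d$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A transverse point is a component of degree one, which gives the middle inequality. The outer two follow from Lemmas~\ref{lem:lower} and~\ref{lem:upper}, with $\delta=\eps/20$, since~\eqref{eq:limit} lets us absorb $1/\kappa_{d,p}$ into $C$.

For the last claim, there are $O(\ell^{2N-2})$ types with $\sum(m_i+n_i)=\ell$ and a given value of $\nu$, and each has $O(d^{\ell-\delta\nu})$ components other than transverse points. Summing over $\nu$ and over $\ell\leq T$ gives $O(T^{2N-2}d^T)$ such components in all. On the other hand, fix $\nu_0\geq 2$ with $Cd^{-\delta\nu_0}\leq 1/2$. For large $T$ there are $\gg T^{2N-1}$ types with $\sum(m_i+n_i)=T$ and all $m_i,n_i\geq\nu_0$, and each has $\gg d^T$ transverse points.
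\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
By Lemma~\ref{lem:moduli} and the Jacobian criterion, $Z(\mm,\nn)$ is \'etale over $\ZZ$ at a transverse point. Hensel's lemma gives a unique lift to $W(\FF_q)$. Its generic fibre is an isolated point of $Z(\mm,\nn)_\QQ$, and so is algebraic. Distinct points have distinct lifts, so the lifts are $t_{\overline{\FF}_p}(\mm,\nn)$ in number.

The post-critical cycles of a flexible Latt\`es map have length at most two. So for $\nu\geq 3$, Thurston rigidity~\cite{DH} shows that $Z_\CC(\mm,\nn)$ is finite, and its cardinality is $\deg Z_\CC(\mm,\nn)$. The proportion now comes from Theorem~\ref{thm:main} in characteristics $p$ and $0$, and the last claim is~\eqref{eq:limit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
The lemmas were proved for polynomials as well, and the two proofs above apply unchanged. Suppose now that $p>d$ or $p=0$. We use a variant of the coordinates of Branner and Hubbard~\cite{BH}, putting $c_1=0$ and
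\[
f(z)=u^d+d\int_0^z\prod_{i=1}^{d-1}(t-c_i)\,dt.
\]
The normalized conjugate of $f$ has leading coefficient $u^{d(d-1)}$, so the part of $\AA^{d-1}$, with coordinates $(u,c_2,\ldots,c_{d-1})$, on which $u\neq 0$ is an \'etale cover of $X$ of degree $d(d-1)$.

The $f(c_i)$ are forms of degree $d$, and they have no common zero other than the origin. This is the triviality of the critical nullcone of~\cite{Ingram}: if $f$ has $e$ distinct roots, then exactly $d-e$ of its $d-1$ critical points are roots, so the vanishing of every $f(c_i)$ forces $f=z^d$. Now $f^a(c_i)$ has leading form $f(c_i)^{d^{a-1}}$, so $\Phi_a$ has degree $d^{a(d-1)}$ on $\AA^{d-1}$. Hence $\kappa=1/(d(d-1))$.

The same leading forms show that the equations~\eqref{eq:relations} have no solutions at infinity, so $Z_k(\mm,\nn)$ is finite. The constant is the same in characteristics $p$ and $0$, so the transverse points over $\overline{\FF}_p$, and their lifts, account for all but a proportion $O(d^{-\delta\nu})$ of the points on their respective sides.
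\end{proof}

\end{document}
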